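\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\HdC}{\mathbf H^{2}_{\mathbb C}}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bp}{\mathbf p}
\newcommand{\bq}{\mathbf q}
\newcommand{\bo}{\mathbf o}
\newcommand{\ba}{\mathbf a}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{prop}[theo]{Proposition}
\numberwithin{equation}{section}

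\title{The boundary of the complex hyperbolic Riley slice}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $A$ and $B$ be unipotent elements of ${\rm PU}(2,1)$ with no common fixed
point and with unipotent product. We prove that $\la A,B\ra$ is discrete and free
if and only if $[A,B]$ is not elliptic. We also prove that every group on the
closed curve where $[A,B]$ is parabolic gives a spherical CR uniformisation of the
Whitehead link complement. Both statements were conjectured by Parker and Will.
The proofs rest on a Hermitian form that increases along continued fraction
expansions, and need no computer assistance.
\end{abstract}
{\small AMS classification 22E40, 51M10, 57M50}

\section{Introduction}

\subsection{Context and motivation}

A subgroup of ${\rm PSL}(2,\C)$ generated by two non-commuting parabolic maps
depends on one complex parameter. The parameters for which it is discrete and free
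form the Riley slice \cite{KS}. Its boundary is a complicated curve, along which
infinitely many different words become parabolic. In \cite{PW}, Parker and Will
introduced an analogue of this slice for the complex hyperbolic plane $\HdC$. They
predicted that it is much simpler than its classical model, with the whole boundary
cut out by a single word. The purpose of this article is to prove that prediction.

\subsection{Main definitions and discreteness result}

Let $\cU$ be the set of conjugacy classes of pairs $(A,B)$ in ${\rm PU}(2,1)$ such
that $A$, $B$ and $AB$ are unipotent, and $A$ and $B$ have no common fixed point in
$\partial\HdC$. By \cite{PW}, two Cartan invariants $(\alpha_1,\alpha_2)$ identify
$\cU$ with the square $(-\pi/2,\pi/2)^2$. Moreover $A=ST$ and $B=TS$, where $S$ and
$T$ are regular elliptic of order three. We write $\Gamma=\la S,T\ra$ and
$$
\cG=X^2Y^4-4X^2Y^3+18XY^2-27,\qquad X=4\cos^2\alpha_1,\quad Y=4\cos^2\alpha_2 .
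$$
The commutator $[A,B]$ is parabolic exactly on the closed curve $\cP=\{\cG=0\}$.

\begin{theo}\label{thm-main}
For $(A,B)$ in $\cU$, the following are equivalent.
\begin{enumerate}
\item The group $\la A,B\ra$ is discrete and free.
\item The commutator $[A,B]$ is not elliptic.
\item $\cG\ge0$.
\end{enumerate}
When they hold, $\Gamma$ is discrete and is the free product
$\la S\ra*\la T\ra\cong\Z_3*\Z_3$. Its elements of infinite order are loxodromic,
except for the conjugates of powers of $ST$ and, when $\cG=0$, of $ST^{-1}$.
\end{theo}

This was conjectured in the introduction of \cite{PW}. The main theorem of that
paper gives discreteness and freeness on a smaller disc $\mathcal Z$, where the Ford
domain has its simplest combinatorics. That disc lies in the rectangle
$|\alpha_1|\le\pi/6$, $|\alpha_2|\le\arccos\sqrt{3/8}$, and its closure meets $\cP$ in
only two points. The region $\cG\ge0$ reaches $|\alpha_1|=\arccos\sqrt{3/128}$ and
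$|\alpha_2|=\pi/3$.

On the axis $\alpha_2=0$, the group $\la A,B\ra$ is the even subgroup of an ideal
triangle group, and the equivalence above is the conjecture of Goldman and Parker
\cite{GP}. Schwartz proved it in \cite{S1} and again in \cite{S3}, and Gongopadhyay
and Pratoussevitch have recently given a short proof \cite{GoPr}. On the axis
$\alpha_1=0$ it is the theorem of \cite{PW} on $(3,3,\infty)$-triangle groups.
Kalane and Parker \cite{KP} give sufficient conditions for two arbitrary unipotent
maps to generate a discrete free group. Our proof treats all parameters at once and
uses none of these discreteness results.

\subsection{Spherical CR uniformisations}

Let $\Omega\subset\partial\HdC$ be the domain of discontinuity of $\Gamma$. The
quotient $\Omega/\Gamma$ is known to be the Whitehead link complement at the four
points where $\cP$ meets the axes. This is due to Schwartz \cite{S2} for
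$\alpha_2=0$, and to Parker and Will \cite{PW} for $\alpha_1=0$. Parker and Will also
conjectured the following.

\begin{theo}\label{thm-wlc}
At every point of $\cP$, the manifold $\Omega/\Gamma$ is homeomorphic to the
Whitehead link complement.
\end{theo}

Thus the two known uniformisations are joined by a path of uniformisations. The path
passes through $(\pi/6,\pi/3)$, where $\la A,B\ra$ lies in the Eisenstein--Picard
lattice \cite{PW}. For other deformations of spherical CR uniformisations, see
Schwartz \cite{S4}, Deraux \cite{De} and Acosta \cite{Ac}.

\subsection{Ideas for proofs}

\paragraph{Proof of Theorem \ref{thm-main}.}
An antiholomorphic symmetry found in \cite{PW} extends $\Gamma$ to a representation
of the modular group, so words are described by continued fractions. We construct a
Hermitian form $F$ that does not decrease on null vectors when two partial quotients
are added to a continued fraction. This replaces the Ford domain, whose combinatorics
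we never need.

The form is built from the fixed points of $S^{-1}T$. It is a modification of the
form that defines their Cygan bisector. On the axis $\alpha_2=0$, the same bisector
is the wall used by Gongopadhyay and Pratoussevitch \cite{GoPr}, who also work with
identities between Hermitian forms and a trapping region. Fixed points of the
critical word appear earlier in \cite{S3}. We tilt the wall in two opposite ways and
adapt each tilted wall to an antiholomorphic involution. One inequality, Proposition
\ref{prop-sep}, then covers the whole region $\cG\ge0$.

\paragraph{Proof of Theorem \ref{thm-wlc}.}
The growth of $F$ is uniform along $\cP$. This controls the limit sets and the cusps
well enough to show that the manifolds $\Omega/\Gamma$ form a fibre bundle. One fibre
was identified in \cite{PW}.

\subsection{Organisation of the article}

Section \ref{sec-prelim} recalls what we need from \cite{PW}. Section
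\ref{sec-param} introduces new coordinates and parameters. Section \ref{sec-forms}
defines the Hermitian forms and states their two properties. Theorems \ref{thm-main}
and \ref{thm-wlc} are proved in Sections \ref{sec-disc} and \ref{sec-limit}. The
computations are collected in Section \ref{sec-tech}. We do not classify the discrete
groups with $\cG<0$; such groups exist \cite{DF}, but they are not free.

\section{Preliminary material}\label{sec-prelim}

\subsection{The complex hyperbolic plane}

Our general reference is \cite{Go}. We give $\C^3$ the Hermitian form
\begin{equation}\label{eq-form}
\la Z,Z'\ra=2Z_2\overline{Z_2'}-Z_1\overline{Z_3'}-Z_3\overline{Z_1'},
\end{equation}
and write $\|Z\|$ for the Euclidean norm. Then $\partial\HdC$ is the set of null
lines. Let $p$ be the line through $\bp=(1,0,0)$. Every other boundary point has a
unique lift
$$
(P,z,1),\qquad P=|z|^2-it,\quad z=x+iy,
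$$
and $(x,y,t)\in\R^3$ are its Heisenberg coordinates. An affine function of $(P,z)$
will be identified with the corresponding linear form on $\C^3$. The Cygan distance
$d$ on $\partial\HdC\setminus\{p\}$ satisfies
\begin{equation}\label{eq-cygan}
|\la Z,Z'\ra|=|Z_3|\,|Z'_3|\,d([Z],[Z'])^2 .
\end{equation}
A parabolic map fixing $p$ preserves $d$ and is affine in $(x,y,t)$.

An isometry $\gamma$ of $\HdC$ lifts to a linear or antilinear map of $\C^3$
preserving $\la Z,Z\ra$. The lift is unique up to a unit scalar. So $F\circ\gamma$
is well defined for every real-valued Hermitian form $F$.

\subsection{The groups}

\begin{prop}[Parker and Will {\cite[Section 3]{PW}}]\label{prop-PW}
Use coordinates $(\omega_1,\omega_2,\omega_3)$ in which the Hermitian form is
$2\Re(\omega_1\overline\omega_3)+|\omega_2|^2$, and put $x_1=\sqrt{2\cos\alpha_1}$.
\begin{enumerate}
\item The point $(\alpha_1,\alpha_2)$ of $\cU$ is represented by $A=ST$ and $B=TS$,
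where $T=\iota S\iota$,
$$
S=\begin{bmatrix}
e^{i\alpha_1}&x_1e^{i(\alpha_1-\alpha_2)}&-1\\
-x_1e^{i\alpha_2}&-e^{i\alpha_1}&0\\-1&0&0\end{bmatrix},\qquad
\iota(\omega_1,\omega_2,\omega_3)
=(\overline\omega_3,e^{-i\alpha_1}\overline\omega_2,\overline\omega_1).
$$
The isometry $S$ is regular elliptic of order three, and $\iota$ is an involution.
\item We have $[A,B]=(ST^{-1})^3$. Both $[A,B]$ and $ST^{-1}$ are loxodromic,
parabolic or elliptic according as $\cG$ is positive, zero or negative.
\item Up to conjugation by an isometry, changing the sign of $\alpha_1$ or of
$\alpha_2$ replaces $(S,T)$ by $(S^{-1},T^{-1})$ or $(T^{-1},S^{-1})$.
\end{enumerate}
\end{prop}

By the last item, it suffices to prove both theorems when $\alpha_1,\alpha_2\ge0$.
We assume this from now on.

Put $\varphi=S\iota$. The modular group $\Delta={\rm PSL}(2,\Z)$ is generated by
$\xi\mapsto-1/\xi$ and $\xi\mapsto\xi+1$. Sending these to $\iota$ and $\varphi$
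defines an action of $\Delta$ on $\HdC$, since $\iota^2=(\varphi\iota)^3=1$. We use
the same letters for elements of $\Delta$ and for the isometries they induce. Then
$$
S=\varphi\iota,\qquad T=\iota\varphi,\qquad A=\varphi^2,\qquad B=\iota\varphi^2\iota .
$$
Inside $\Delta$, the elements $S$ and $T$ generate a subgroup $\Z_3*\Z_3$ of index
two, and $A$ and $B$ freely generate the level two congruence subgroup.

For $m,n\ge1$, define the \emph{block}
$$
W_{m,n}=\iota\varphi^{-m}\iota\varphi^n:\ \xi\longmapsto\cfrac1{m+\cfrac1{n+\xi}},
\qquad\text{and put}\quad G=W_{1,1}=S^{-1}T .
$$
Let $\cS$ be the monoid generated by the blocks. Every rational number in $[0,1)$ has
a continued fraction of even length, so it equals $W(0)$ for some $W\in\cS$. Hence
\begin{equation}\label{eq-normal}
\text{every }\gamma\in\Delta\setminus\la\varphi\ra\text{ has the form }
\varphi^{e}W\iota\varphi^{e'},\quad W\in\cS,\ e,e'\in\Z .
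\end{equation}
Also, every hyperbolic element of $\Delta$ is conjugate to a non-trivial element of
$\cS$. Indeed, a cyclically reduced word of infinite order in $\iota$ and $S^{\pm1}$
is conjugate to a positive word in $S\iota=\varphi$ and
$S^{-1}\iota=\iota\varphi^{-1}\iota$. Both occur unless the word is parabolic.

\section{The parameter space}\label{sec-param}

\subsection{Coordinates}

Define
$$
k=\tan\alpha_2,\qquad g=(1+k^2)(1+i\tan\alpha_1)=1+k^2+2i\tau,\qquad
K=9+k^2,\qquad j=\frac{3-k^2}2,
$$
where $\tau$ is real. Set $\omega_1=-\Pi/|g|$, $\omega_2=\sqrt{2/|g|}\,\zeta$ and
$\omega_3=Z_3$. In the coordinates $(\Pi,\zeta,Z_3)$ the Hermitian form is a positive
multiple of \eqref{eq-form}, and we rescale it to be \eqref{eq-form}. Proposition
\ref{prop-PW} gives
\begin{align}
\iota(\Pi,\zeta,Z_3)&=\bigl(|g|\overline Z_3,\ -\overline g\,\overline\zeta/|g|,\
\overline\Pi/|g|\bigr),\label{eq-iota}\\
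\varphi(\Pi,\zeta,1)&=\bigl(\overline\Pi+2(1-ik)\overline\zeta+g,\
\overline\zeta+1+ik,\ 1\bigr).\notag
\end{align}
Now make the Heisenberg translation
\begin{equation}\label{eq-change}
z=\zeta+\frac{1-ik}2,\qquad
P=\Pi+(1+ik)\zeta+\frac{1+k^2}4-i\Bigl(\tau+\frac k2\Bigr).
\end{equation}
In the coordinates $(P,z)$, which are our default, $\varphi$ does not depend on the
parameters:
\begin{equation}\label{eq-phi}
\varphi(P,z,1)=(\overline P+2\overline z+1,\ \overline z+1,\ 1).
\end{equation}
In particular $\varphi$ fixes $\bp$ and preserves $|Z_3|$.

\subsection{A cubic polynomial}

Consider
$$
f(s)=Ks^3+6\tau s^2+(5-3k^2)s-2\tau .
$$
We have $f(s)/(1+k^2)=(2Y+1)s^3+3s^2\tan\alpha_1+(2Y-3)s-\tan\alpha_1$. The
discriminant of the latter polynomial is
$$
4\bigl(27\tan^4\alpha_1+(54-72Y^2)\tan^2\alpha_1-(2Y+1)(2Y-3)^3\bigr)
=-4\,\cG/\cos^4\alpha_1 .
$$
Assume that $\cG\ge0$. Then $f$ does not have three distinct real roots, so there is a
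unique real factorisation
\begin{equation}\label{eq-factor}
f(s)=K(s-\theta)(s^2+2\psi s+\rho)\qquad\text{with}\quad \delta:=\rho-\psi^2\ge0 .
\end{equation}
Moreover $\delta=0$ if and only if $\cG=0$. This is how non-ellipticity enters the
proof. We shall use the following abbreviations:
\begin{gather*}
r=1+\rho,\qquad b=1+3\rho,\qquad h=\frac{K\theta}2,\qquad \mu=j+h\psi,\qquad
D=\frac{1-3\theta^2}{1+\theta^2},\\
\eta=\frac{16\,\theta}{K(1+\theta^2)},\qquad \epsilon=k\eta,\qquad
\nu=(1-D)r+D(1+\psi^2).
\end{gather*}

\begin{lem}\label{lem-id}
When $\cG\ge0$, we have
\begin{gather}
2\psi=b\theta,\qquad \tau=h\rho,\qquad K\psi=bh=h+3\tau,\label{I1}\\
4h\psi=Kb\theta^2=K\rho-5+3k^2,\qquad 4\mu=1+k^2+K\rho,\qquad j=D\mu,\label{I2}\\
\eta h=2(1-D),\qquad \eta\mu=2\psi,\qquad
2k\epsilon=6\theta-D\theta(1+9\rho)=h-D(\tau+j\psi),\label{I3}\\
D\nu=1-\epsilon^2,\qquad \nu j=\mu-2k\epsilon\psi,\qquad
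\nu h=\tau+j\psi+2k\epsilon .\label{I4}
\end{gather}
The numbers $\theta$, $\psi$, $h$ and $j$ are non-negative, $D$ and $\epsilon$ lie in
$[0,1]$, and
\begin{gather}
\theta^2\le\frac{4\rho}{b^2}\le\frac13,\qquad k^2\le3,\qquad h\le2\sqrt3,\qquad
1+\psi^2\le\nu\le r\le\frac83,\label{B1}\\
D\ge\frac{(1-3\rho)^2}{r(1+9\rho)},\qquad K\le\frac{32\,b}{3r^2},\qquad
k^2r\le\frac{13}3 .\label{B2}
\end{gather}
The first two inequalities of \eqref{B2} are equalities when $\delta=0$.
\end{lem}

The proof is in Section \ref{sec-proof-id}. On $\cP$ we therefore have
$\rho=\psi^2$, $\theta=2\psi/b$ and $K=32b/(3r^2)$, that is,
$3r^2k^2=(5-3\psi^2)(1+9\psi^2)$. Conversely, for $0\le\psi\le\sqrt{5/3}$ these
formulae and $\tau=h\rho$ define a parameter satisfying \eqref{eq-factor}. So the
part of $\cP$ in the first quadrant is the arc
\begin{equation}\label{eq-arc}
\psi=\sqrt{5/3}\,\sin\sigma,\qquad
k=\frac{\sqrt{5(1+9\psi^2)/3}}{1+\psi^2}\,\cos\sigma,\qquad \sigma\in I=[0,\pi/2].
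\end{equation}
All our quantities are smooth in $\sigma$. The endpoint $\sigma=0$ is
$(0,\arccos\sqrt{3/8})$, and the endpoint $\sigma=\pi/2$ is
$(\arccos\sqrt{3/128},0)$. By \eqref{B1}, $D$ vanishes only when $\rho=\psi^2=1/3$,
which is a single point of this arc.

\section{Two Hermitian forms and their translates}\label{sec-forms}

Assume that $\cG\ge0$. Put $M=h\psi+K\rho/4$ and define linear forms
\begin{align*}
v&=(3-ik)z-ih,\\
u&=P+M-\tfrac32ik-i\psi v\ =\ P-\psi(k+3i)z+\tfrac14K\rho-\tfrac32ik .
\end{align*}
At a boundary point $(P,z,1)$ we have
\begin{equation}\label{eq-Reu}
\Re u=\bigl|z-\tfrac12\psi(k-3i)\bigr|^2+\tfrac14K\delta .
\end{equation}
Also $u(\bp)=1$ and $v(\bp)=0$. So when $\delta>0$, the form $u$ vanishes on no
non-zero null vector. As motivation only, we mention that $u\pm\sqrt\delta\,v$ are
then, up to sign, the Hermitian products with the two fixed points of $G$.

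Define Hermitian forms
$$
H_\pm=\pm\Re(v\overline u)-\frac{1\pm\epsilon}{2\nu}\,|u|^2,\qquad
F_+=H_+,\qquad F_-=H_-\circ\varphi^{-1}.
$$
Everything rests on the next two results, which are proved in Sections
\ref{sec-proof-refl} and \ref{sec-proof-sep}.

\begin{prop}\label{prop-refl}
We have $F_\pm+F_\pm\circ\iota\ge0$ on $\C^3$, with equality when $\delta=0$.
\end{prop}

\begin{prop}\label{prop-sep}
For every $n\ge1$ and every boundary point $Z=(P,z,1)$,
$$
H_+(Z)+H_-(\varphi^nZ)\le-n^3/40 .
$$
\end{prop}

For a null vector $Z$ and $n\ge1$, put $e_n(Z)=-F_+(Z)-F_-(\varphi^nZ)$. The
definition of $H_\pm$ and Proposition \ref{prop-sep} give
\begin{equation}\label{eq-en}
e_1(Z)=\frac{|u(Z)|^2}\nu,\qquad e_n(Z)\ge\frac{(n-1)^3}{40}\,|Z_3|^2 .
\end{equation}
Since $e_n(\bp)=1/\nu$, we have $e_n(Z)>0$ whenever $n\ge2$ and $Z\ne0$. From now on
we write $F=F_+$.

\begin{coro}\label{cor-mono}
For every null vector $Z$ and all $m,n\ge1$,
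$$
F(W_{m,n}Z)\ \ge\ F(Z)+e_n(Z)+e_m(\varphi^{-m}\iota\varphi^nZ)\ \ge\ F(Z).
$$
The first inequality is an equality when $\delta=0$.
\end{coro}

\begin{proof}
Let $Z'=\iota\varphi^nZ$. By Proposition \ref{prop-refl},
\begin{gather*}
F_-(Z')\ge-F_-(\varphi^nZ)=F_+(Z)+e_n(Z),\\
F_+(\iota\varphi^{-m}Z')\ge-F_+(\varphi^{-m}Z')=F_-(Z')+e_m(\varphi^{-m}Z').\qedhere
\end{gather*}
\end{proof}

\section{Discreteness: proof of Theorem \ref{thm-main}}\label{sec-disc}

Conditions 2 and 3 are equivalent by Proposition \ref{prop-PW}. Suppose that $[A,B]$
is elliptic. It is not the identity, because $A$ and $B$ have different fixed points.
If $\la A,B\ra$ is discrete, then $[A,B]$ has finite order, and the group is not
free. So 1 implies 2.

Now assume that $\cG\ge0$, and put $\bo=\iota\bp$. Since $\epsilon\ge0$, we have
$F(\bp)\le-1/(2\nu)$. Proposition \ref{prop-refl} then gives $F(\bo)\ge1/(2\nu)$. The
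set $\{F\ge0\}\subset\partial\HdC$ is compact and does not contain $p$. So there is a
constant $C>0$ with
\begin{equation}\label{eq-height}
F(Z)\le C|Z_3|^2\qquad\text{for all null vectors }Z .
\end{equation}
Let $\gamma=\varphi^eW\iota\varphi^{e'}$ be as in \eqref{eq-normal}. By Corollary
\ref{cor-mono},
\begin{equation}\label{eq-gap}
|\la\gamma\bp,\bp\ra|^2=|(W\bo)_3|^2\ge\frac{F(W\bo)}C\ge\frac{F(\bo)}C\ge\frac1{2\nu C}.
\end{equation}
As $\la\bp,\bp\ra=0$, any element of $\Delta$ that induces an isometry close to the
identity lies in $\la\varphi\ra$. By \eqref{eq-phi}, $\varphi^e$ translates $x$ by
$e$. Hence the representation of $\Delta$ is discrete and faithful. This proves
condition 1, and shows that $\Gamma$ is discrete and equal to $\la S\ra*\la T\ra$.

It remains to find the type of an element $\gamma\in\Gamma$ of infinite order. If
$\gamma$ is parabolic in $\Delta$, it is conjugate in $\Delta$ to a power of
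$\varphi^2=ST$. Otherwise it is conjugate in $\Delta$ to a non-trivial $W\in\cS$.
Suppose that $\delta>0$, or that $W$ is not a power of $G$. Then \eqref{eq-Reu},
\eqref{eq-en} and Corollary \ref{cor-mono} give $F(WZ)>F(Z)$ for all non-zero null
vectors. By compactness,
$$
F(WZ)\ge F(Z)+c\|Z\|^2
$$
on null vectors, for some $c>0$. A parabolic map has a null eigenvector with
eigenvalue of modulus one, so $W$ is not parabolic. If $W$ were elliptic, then
$\|W^nZ\|$ would be bounded above and below while $F(W^nZ)\to\infty$, which is
impossible. So $W$ is loxodromic.

Finally, $G^{-1}$ is conjugate to $ST^{-1}$. Since $\varphi$ centralises $A$ and
$\iota$ inverts $G$, conjugacy in $\Delta$ to a power of $A$ or $G$ implies conjugacy
in $\Gamma$ to such a power. \qed

\section{The limit groups}\label{sec-limit}

In this section the parameter runs over the arc \eqref{eq-arc}, so $\delta=0$. The
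group $\Delta$ acts smoothly on $\cY=I\times\partial\HdC$, preserving the fibres over
$I$. A boundary point depending on $\sigma$ is regarded as a section of $\cY\to I$.
The letter $c$ denotes positive constants independent of $\sigma$.

\subsection{The two cusps}

We have $u=-\la\,\cdot\,,\bq\ra$, where
$$
\bq=\bigl(\tfrac14K\rho+\tfrac32ik,\ \tfrac12\psi(k-3i),\ 1\bigr)
$$
is a null vector. The map $G$ is parabolic. Corollary \ref{cor-mono} forces $u$ to
vanish on its null eigenvector, so $G$ fixes $q=[\bq]$. The involution $\iota$
inverts $G$, so it also fixes $q$. Thus $\Delta_q=\la\iota,G\ra$ fixes $\bq$ up to
unit scalars and preserves $|u|$. Since $\varphi^{-1}\iota\varphi=\iota G$, Corollary
\ref{cor-mono} becomes
\begin{equation}\label{eq-G}
F\circ G=F+2|u|^2/\nu .
\end{equation}
By \eqref{eq-gap} the stabiliser of $p$ in $\Delta$ is $\la\varphi\ra$. As $G$ is
hyperbolic in $\Delta$, it follows that $q\notin\Delta p$ for every $\sigma$.

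\begin{lem}\label{lem-radial}
The group $\la G\ra$ acts properly on $\cY\setminus q$. There is a smooth proper
function $R_q:(\cY\setminus q)/\la G\ra\to[0,\infty)$ whose restrictions to the
fibres have no critical points where $R_q$ is large. The same holds for $A$ and $p$,
with a function $R_p$.
\end{lem}

\begin{proof}
Choose coordinates, smooth in $\sigma$ and preserving \eqref{eq-form}, in which
$\bq=(1,0,0)$. Then $u=Z_3$. The number $v(\bq)=-i(h+K\psi/2)$ is purely imaginary,
so $\xi=\frac\nu2\Re(v/u)$ is affine in the new Heisenberg coordinates. By
\eqref{eq-G}, $\xi\circ G=\xi+1$. This proves properness.

Complete $\xi$ to affine coordinates $(\xi,\mathbf y)\in\R\times\R^2$, smoothly in
$\sigma$. Let $\chi\ge0$ be smooth, compactly supported and positive on $[0,1]$. Put
$$
R_q=\sum_{n\in\Z}\chi(\xi+n)\,|\mathbf y\circ G^n|^2 .
$$
This function is $G$-invariant. For $(\sigma,\xi)\in I\times[0,1]$ it is a quadratic
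polynomial in $\mathbf y$ with bounded coefficients and uniformly positive definite
leading part. So it has the required properties. For $A$, use $\xi=x/2$.
\end{proof}

\subsection{Uniform control of the limit sets}

A \emph{cusp vector} is one of the vectors $\gamma\bp$, for
$\gamma\in\Delta/\la\varphi\ra$, or $\gamma\bq$, for $\gamma\in\Delta/\Delta_q$. It
depends on $\sigma$, is defined up to a unit scalar, and gives a \emph{cusp section}
of $\cY$. Let $\cC$ be the closure of the union of the cusp sections.

\begin{lem}\label{lem-uniform}
\begin{enumerate}
\item There is a compact set $\cK_p\subset\cY\setminus p$ such that the section of
each cusp vector other than $\bp$ lies in $A^n\cK_p$ for some $n$. There is a similar
set $\cK_q\subset\cY\setminus q$ for $\bq$ and $G$.
\item For each $R$, only finitely many cusp vectors $\ba$ satisfy
$\min_\sigma\|\ba\|\le R$.
\item If $(\sigma,[Z])\in\cC$, then $\inf_{\ba}|\la Z,\ba\ra|=0$, the infimum being
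over all cusp vectors.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cB=\{F\ge0\}\subset\cY$. This set is compact, misses $p$, and contains $q$ and
$o=[\bo]$. Every block maps it into itself.

We first check that $\varphi^n\cB$ misses $o$ for $n\ge1$. We have
$F_-(\bo)=-F_-(\bp)\ge0$. So if $Z=\varphi^{-n}\bo$ lay over $\cB$, we would have
$e_n(Z)\le0$. This forces $n=1$ and $[Z]=q$, contradicting $q\notin\Delta p$. Since
$\varphi^n\cB\to p$, the set $o\cup\bigcup_{n\ge1}\iota\varphi^n\cB$ is compact and
misses $p$. This has two consequences.

First, for $Z$ over $\cB$ we have
$|(\iota\varphi^nZ)_3|\ge c\|\iota\varphi^nZ\|$. Both $|Z_3|$ and
$|(\iota\varphi^nZ)_3|$ are therefore at least $c\|Z\|$. By \eqref{eq-en} and
Corollary \ref{cor-mono},
\begin{equation}\label{eq-block}
F(W_{m,n}Z)\ge F(Z)+c\,(m+n)\|Z\|^2\qquad\text{for $Z$ over $\cB$ and }(m,n)\ne(1,1).
\end{equation}
Secondly,
\begin{equation}\label{eq-limits}
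W_{m,n}\cB\to o\ \text{ as $m\to\infty$, uniformly in $n$};\qquad
W_{m,n}\cB\to\iota\varphi^{-m}o\ \text{ as $n\to\infty$}.
\end{equation}
Let $\cK_q$ be the closure of the union of the sets $W_{m,n}\cB$ with
$(m,n)\ne(1,1)$. It contains $o$. It misses $q$ by \eqref{eq-block} and
\eqref{eq-limits}, because $F(\bq)=0$ and $q\notin\Delta p$.

Let $\xi_0\in(0,1)$ be the attracting fixed point of $G$ on the real line. Its
partial quotients all equal $1$, and its stabiliser in $\Delta$ is $\la G\ra$. The
continued fraction of any point of $\Delta\xi_0$ ends in $1$'s. Together with
\eqref{eq-normal}, this shows that each cusp vector other than $\bp$ has the form
\begin{equation}\label{eq-cusp}
\varphi^eW\bo\quad\text{or}\quad\varphi^eW\bq,\qquad W\in\cS,\ e\in\Z .
\end{equation}
In the second case we may assume that the rightmost block of $W$, if there is one,
is not $G$.

\emph{Part 1.} By \eqref{eq-cusp} we can take $\cK_p=\cB\cup\varphi\cB$. Now consider
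a cusp vector $\gamma\bp$ or $\gamma\bq$ other than $\bq$. The point $\gamma(\infty)$
or $\gamma(\xi_0)$ of the real projective line is not fixed by $G$, so a power of $G$
moves it into $(0,1)$. The cusp vector then takes the form \eqref{eq-cusp} with
$e=0$. Removing the leading blocks $G$ from $W$ leaves a vector over $\cK_q$.

\emph{Part 2.} Write $W=W_{m_1,n_1}\cdots W_{m_l,n_l}$ in \eqref{eq-cusp}, and apply
the blocks one at a time. We have $F\ge c$ from the start in the case of $\bo$, and
after the first block in the case of $\bq$. So all the vectors that occur have norm
at least $c$. By \eqref{eq-block}, a block $W_{m,n}\ne G$ increases $F$ by at least
$c(m+n)$. A maximal run of blocks $G$ starts from a vector over $\cK_q$, where
$|u|\ge c$, and $G$ preserves $|u|$. So each of these blocks increases $F$ by at
least $c$, by \eqref{eq-G}. Using \eqref{eq-height}, whose constant is uniform on
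$I$, we get
$$
\|\ba\|^2\ge|\ba_3|^2\ge c\sum_i(m_i+n_i).
$$
Only finitely many $W$ are therefore possible. For each of them,
$\min_\sigma\|\ba\|\to\infty$ as $|e|\to\infty$.

\emph{Part 3.} We may assume that the point lies on no cusp section. Let
$\cC_0\subset\cB$ be the closure of the union of the sections $Wo$ and $Wq$, for
$W\in\cS$. After applying a power of $\varphi$, the point lies in $\cC_0$. By
\eqref{eq-limits}, a point of $\cC_0$ that is on no cusp section lies in
$W_{m,n}\cC_0$ for some block. So there are blocks $W_1,W_2,\dots$ such that
$Z_{(l)}=(W_1\cdots W_l)^{-1}Z$ lies over $\cB$ for every $l$. The numbers
$F(Z_{(l)})$ are non-negative. By \eqref{eq-G} and \eqref{eq-block},
$$
F(Z_{(l-1)})-F(Z_{(l)})\ge
c\min\bigl\{|\la Z_{(l)},\bp\ra|,\ |\la Z_{(l)},\bq\ra|\bigr\}^2 .
$$
The right side therefore tends to $0$. The two terms in the minimum are
$|\la Z,W_1\cdots W_l\bp\ra|$ and $|\la Z,W_1\cdots W_l\bq\ra|$, which proves the
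claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm-wlc}}

The fibre of $\cC$ over $\sigma$ is closed and $\Gamma$-invariant, so it contains the
limit set of $\Gamma$. Conversely, by parts 2 and 3 of Lemma \ref{lem-uniform}, each
of its points is a limit of parabolic fixed points of the group with parameter
$\sigma$. Hence the fibres of the open set $\cX=\cY\setminus\cC$ are the domains of
discontinuity.

For a cusp vector $\ba$, define the closed set
$$
\cF_\ba=\bigl\{(\sigma,[Z])\in\cY:\ |\la Z,\ba\ra|\le|\la Z,\ba'\ra|
\text{ for all cusp vectors }\ba'\bigr\}.
$$
By part 3, $\cF_\ba$ meets $\cC$ only in the section of $\ba$. On a compact subset of
$\cX$ we have $|\la Z,\ba\ra|\ge c\|Z\|\,\|\ba\|$ for all $\ba$. By part 2, the sets
$\cF_\ba$ form a locally finite cover of $\cX$.

The group $\Gamma$ has two orbits of cusp vectors, those of $\bp$ and $\bq$, with
stabilisers $\la A\ra$ and $\la G\ra$. By Lemma \ref{lem-radial}, it acts properly on
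$\cX$. It acts freely, because its non-trivial torsion elements are conjugate to
$S^{\pm1}$ or $T^{\pm1}$, and these have no fixed point in $\partial\HdC$. Thus
$\cX/\Gamma\to I$ is a smooth submersion with fibres $\Omega/\Gamma$.

Next we describe the ends. For $\ba\ne\bp$, formula \eqref{eq-cygan} gives
$$
|\la Z,\ba\ra|=|\la Z,\bp\ra|\,|\la\ba,\bp\ra|\,d([Z],[\ba])^2 .
$$
By parts 1 and 2, $|\la\ba,\bp\ra|\ge c$. By part 1, $d([Z],[\ba])\to\infty$
uniformly in $\ba$ and $\sigma$ as $R_p\to\infty$. So for large $R$ the set
$\{R_p\ge R\}$ lies in $\cF_\bp$ and meets no other $\cF_\ba$. The same argument
applies at $q$. Hence $\{R_p\ge R\}/\la A\ra$ and $\{R_q\ge R\}/\la G\ra$ embed
disjointly in $\cX/\Gamma$. The rest of $\cX/\Gamma$ is covered by
$$
\bigl(\cF_\bp\cap\{R_p\le R\}\bigr)/\la A\ra\qquad\text{and}\qquad
\bigl(\cF_\bq\cap\{R_q\le R\}\bigr)/\la G\ra,
$$
which are compact.

Using Lemma \ref{lem-radial} and a partition of unity, choose a vector field on
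$\cX/\Gamma$ that projects to $\partial/\partial\sigma$ and preserves $R_p$ and $R_q$
far out in the two ends. Its trajectories remain in compact sets. Its flow therefore
gives diffeomorphisms between all the fibres. The fibre over $\sigma=0$ is the
manifold at infinity of $\Gamma$ at $(0,\arccos\sqrt{3/8})$. By \cite[Section 6]{PW},
it is homeomorphic to the Whitehead link complement. \qed

\section{Technicalities}\label{sec-tech}

\subsection{The parameters: proof of Lemma \ref{lem-id}}\label{sec-proof-id}

Comparing coefficients in \eqref{eq-factor} gives
$$
2\tau=K\theta\rho,\qquad 6\tau=K(2\psi-\theta),\qquad 5-3k^2=K(\rho-2\psi\theta).
$$
These imply \eqref{I1} and the first two parts of \eqref{I2}. They also give
\begin{equation}\label{eq-16j}
16j=K+3(5-3k^2)=Kb(1-3\theta^2),\qquad 16\mu=Kb(1+\theta^2).
\end{equation}
Hence $j=D\mu$ and $\eta\mu=2\psi$. From $1-D=4\theta^2/(1+\theta^2)$ and
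$3+D=4/(1+\theta^2)$ we get $\eta h=2(1-D)$ and $K\eta=4\theta(3+D)$. Since
$4k^2=K-6j$ and $\eta j=2D\psi$,
\begin{equation}\label{eq-keps}
2k\epsilon=2\theta(3+D)-6D\psi=6\theta-D\theta(1+9\rho).
\end{equation}
On the other hand, $K=12-2j$ gives $h=6\theta-D\mu\theta$. Also
$\tau+j\psi=\theta(K\rho+jb)/2$ and $\mu+(K\rho+jb)/2=1+9\rho$. This completes
\eqref{I3}.

Multiplying $h-2k\epsilon=D(\tau+j\psi)$ by $\eta/2$ gives
$1-D-\epsilon^2=D(\nu-1)$, which is the first part of \eqref{I4}. Then
$\nu j=(1-\epsilon^2)\mu=\mu-2k\epsilon\psi$. Finally,
$$
\nu h=h+(1-D)\tau+D\psi(\mu-j)=\tau+j\psi+h-D(\tau+j\psi)=\tau+j\psi+2k\epsilon .
$$

We turn to the inequalities. From $\psi^2\le\rho$ we get
$\theta^2\le4\rho/b^2\le1/3$. Since $\tau\ge0$, we have $\theta\ge0$ if $\rho>0$, and
$\theta=0$ if $\rho=0$. So $0\le D\le1$, and $j\ge0$ by \eqref{eq-16j}. This gives
$k^2\le3$, $K\le12$ and $h\le2\sqrt3$. It also gives $1+\psi^2\le\nu\le r$ and
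$0\le\epsilon\le1$. Substituting $\theta^2\le4\rho/b^2$ in $D$ gives the first
inequality of \eqref{B2}. By \eqref{eq-16j},
$$
96=8K+16j=K\bigl(8+b(1-3\theta^2)\bigr)\ge9Kr^2/b,
$$
which is the second. Both are equalities when $\delta=0$. As $K\ge9$ and $b=3r-2$, we
obtain $27r^2\le96r-64$, so $r\le8/3$. Lastly,
$$
k^2r=Kr-9r\le32-\frac{64}{3r}-9r\le32-16\sqrt3<\frac{13}3 .\eqno\qed
$$

\subsection{The involution: proof of Proposition \ref{prop-refl}}\label{sec-proof-refl}

Replacing $k$ by $-k$ changes the sign of $\epsilon$, fixes $g$ and the other
parameters of Section \ref{sec-param}, and preserves \eqref{I1}--\eqref{I4}. In this
proof we allow either sign of $k$. In the coordinates $(\Pi,\zeta)$, formula
\eqref{eq-change} gives
\begin{align*}
v&=(3-ik)\zeta+v_0,& v_0&=j-i(h+2k),\\
u&=\Pi+(1+ik)\zeta+u_0-i\psi v,& u_0&=\mu+h\psi-i(\tau+2k).
\end{align*}
We have $\varphi^{-1}(P,z)=(\overline P-2\overline z+1,\overline z-1)$. It follows
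that $\overline{u\circ\varphi^{-1}}$ and $-\overline{v\circ\varphi^{-1}}$ are given by
these same expressions with $(k,\zeta)$ replaced by $(-k,-\zeta)$. So this
substitution turns $F_+$ into $F_-$. The map $\zeta\mapsto-\zeta$ commutes with
\eqref{eq-iota}, so it suffices to treat $F_+$. By continuity along the arc
\eqref{eq-arc}, we may assume that $D>0$.

Put
$$
\lambda=\frac{\nu}{1+\epsilon}=\frac{1-\epsilon}D>0,\qquad
\kappa=(\lambda+i\psi)(3-ik)-(1+ik).
$$
By \eqref{I2} and \eqref{I3}, $\lambda j=\mu-2k\psi$ and
$\lambda(h+2k)=2k+\tau+j\psi$. Therefore
$$
(\lambda+i\psi)v_0=u_0,\qquad
(\lambda+i\psi)\overline v_0=(j+2ik)(1+2i\psi)+i\tau .
$$
The first equation says that $u-\lambda v=\Pi-\kappa\zeta$. Combine the second with
$(3-ik)(j+2ik)=K(1+ik)/2$ and $K\psi=h+3\tau$. This gives
$$
\kappa\overline v_0=(1+ik)(3+k^2-2ik+3i\tau)+i\tau(3-ik)=(3+ik)g .
$$
In particular $\kappa\ne0$. Moreover, by \eqref{I2},
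$$
|\kappa|^2=K(\lambda^2+\psi^2)+1+k^2-4(\lambda j+2k\psi)=K(\lambda^2-\delta).
$$
Now \eqref{eq-iota} gives
$$
\overline{v\circ\iota}=\frac{\overline v_0\Pi-(3+ik)g\zeta}{|g|}
=\frac{\overline v_0}{|g|}\,(u-\lambda v).
$$
Hence $|u-\lambda v|^2=(\lambda^2-\delta)|v\circ\iota|^2$, and
$$
2\lambda F_+=\lambda^2|v|^2-|u-\lambda v|^2
=\lambda^2|v|^2-(\lambda^2-\delta)|v\circ\iota|^2 .
$$
Adding this to its composite with $\iota$, we find
$$
2\lambda\,(F_++F_+\circ\iota)=\delta\bigl(|v|^2+|v\circ\iota|^2\bigr).\eqno\qed
$$

\subsection{The translates: proof of Proposition \ref{prop-sep}}\label{sec-proof-sep}

Here $k\ge0$ again. For real $s$, let $L_s(P,z)=(P+2sz+s^2,z+s)$, and let
$J(P,z)=(\overline P,\overline z)$. These maps commute, and $\varphi^n=L_nJ^n$. So we
must show that
$$
\Phi_n:=-H_+\circ L_{-n/2}-H_-\circ L_{n/2}J^n\ \ge\ n^3/40
$$
at every point with $P=|z|^2-it$ and $z=x+iy$.

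We have $\Re(v\overline u)=\Re\bigl(v(\overline P+M+\frac32ik)\bigr)=E+O$, where
$$
E=3\Re(z\overline P)+3\bigl(M+\tfrac12k^2\bigr)x+\tfrac32kh,\qquad
O=\Im\bigl((kz+h)\overline P\bigr)+k\bigl(M-\tfrac92\bigr)y .
$$
Here $E\circ J=E$ and $O\circ J=-O$. Expanding gives
\begin{gather*}
E\circ L_{n/2}-E\circ L_{-n/2}=nE_n,\qquad
E_n:=9|z|^2+\tfrac34n^2+3M+\tfrac32k^2,\\
O\circ L_s=O+s(kt-2hy)-ks^2y .
\end{gather*}
Put $u_+=u\circ L_{-n/2}$ and $u_-=u\circ L_{n/2}J^n$. Then
\begin{equation}\label{eq-Phi}
\Phi_n=nE_n+\frac{(1+\epsilon)|u_+|^2+(1-\epsilon)|u_-|^2}{2\nu}+
\begin{cases}n(kt-2hy)&\text{if $n$ is even},\\
-2O+\frac12kn^2y&\text{if $n$ is odd}.\end{cases}
\end{equation}

\paragraph{Even $n$.}
The mean of $-\Im u_+$ and $-\Im u_-$ with weights $(1\pm\epsilon)/2$ is
$$
t'=t+\psi(3x+ky)+\tfrac32k+\epsilon n\bigl(y-\tfrac32\psi\bigr).
$$
By convexity, the middle term of \eqref{eq-Phi} is at least $t'^2/\nu$. Express $t$
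in terms of $t'$, use $nkt'+t'^2/\nu\ge-n^2k^2\nu/4$, and discard the non-negative
term $\frac32\epsilon n^2k\psi$. We obtain
$$
\frac{\Phi_n}n\ge9|z|^2-3k\psi x-(2h+k^2\psi+\epsilon nk)y
+\frac34n^2+3M-\frac14nk^2\nu .
$$
Minimise over $z$, and use $k^2\le3$, $\epsilon\le1$, $k^2\nu\le13/3$ and $n\ge2$:
$$
\frac{\Phi_n}n\ge\Bigl(\frac34-\frac16-\frac{13}{24}\Bigr)n^2
+3M-\frac34\psi^2-\frac{(2h+3\psi)^2}{18}.
$$
By \eqref{I1} we have $h\le12\psi$ and $h\le K\psi$. So
$$
\frac34\psi^2+\frac{(2h+3\psi)^2}{18}\le\frac{10}3h\psi+\frac54\psi^2
\le3h\psi+\frac{21}4\psi^2\le3M,
$$
where the last step uses $K\rho\ge9\psi^2$. Thus $\Phi_n\ge n^3/24$.

\paragraph{Odd $n$: elimination of $t$.}
Now $u_+=U-V$ and $\overline{u_-}=U+V$, where
$$
U=P-k\psi z+\tfrac14(n^2+K\rho)+\tfrac32in\psi,\qquad
V=n\bigl(z-\tfrac12k\psi\bigr)+3i\bigl(\psi z+\tfrac12k\bigr).
$$
Since $D\nu=1-\epsilon^2$, the middle term of \eqref{eq-Phi} equals
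$|U-\epsilon V|^2/\nu+D|V|^2$. Put $N=kz+h+\frac32i$. As $\Re P=|z|^2$,
$$
-2O=-2\Im(N\overline P)+3|z|^2-k(2M-9)y .
$$
Write $P=(U-\epsilon V)+\epsilon V-(U-P)$ and use
$$
|U-\epsilon V|^2/\nu-2\Im\bigl(N\,\overline{(U-\epsilon V)}\bigr)\ge-\nu|N|^2 .
$$
Expanding $2\Im\bigl(N\,\overline{(U-P)}\bigr)$, we find $\Phi_n\ge Q_n$, where $Q_n$
depends only on $z$:
\begin{equation}\label{eq-Qn}
\begin{split}
Q_n={}&(9n+3)|z|^2-3(n+1)k\psi x+k(9+n^2)y+\tfrac34(n+1)(n^2+K\rho)+\tfrac32nk^2\\
&-\nu|N|^2-2\epsilon\Im(N\overline V)+D|V|^2 .
\end{split}
\end{equation}

\paragraph{Odd $n$: reduction to $n=1$.}
For $n\ge3$, subtraction gives
\begin{align*}
\frac{Q_n-Q_1}{n-1}={}&9|z|^2-3(k\psi+\epsilon)x+\ell y
+\tfrac34\bigl((n+1)^2+1+K\rho\bigr)\\
&+\tfrac32k^2+\tfrac32\epsilon k\psi+D(n+1)\bigl|z-\tfrac12k\psi\bigr|^2,
\end{align*}
where $\ell=k(n+1)+\epsilon(k^2\psi+2h)+3kD(1+\psi^2)$. Since
$D(1+\psi^2)\le D\nu\le1$, we have $0\le\ell\le\sqrt3(n+8)+3\psi$. Discard the last
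term above and minimise over $z$. The two losses are
$$
\frac{(k\psi+\epsilon)^2}4\le\frac34\psi^2+\frac14+\frac12\epsilon k\psi,\qquad
\frac{\ell^2}{36}\le\frac3{32}(n+8)^2+\frac94\psi^2 .
$$
For the second we used $(s+s')^2\le\frac98s^2+9s'^2$. As $K\rho\ge9\psi^2$ and
$n+8\le\frac{11}4(n+1)$, we get
$$
\frac{Q_n-Q_1}{n-1}\ge\Bigl(\frac34-\frac{363}{512}\Bigr)(n+1)^2\ge\frac{(n+1)^2}{25}.
$$
So $Q_n\ge Q_1+n^3/25$. It remains to prove that $Q_1\ge1/40$.

\paragraph{The case $n=1$.}
Put $z=w-ik/2$. Then $N=kw+h+ij$ and $V=(1+3i\psi)w+k(\psi+i)$. The first line of
\eqref{eq-Qn} becomes $12|w|^2-6k\psi\Re w-2k\Im w+6\mu-2k^2$. Hence
$$
Q_1=a|w|^2-2k(\beta_1\Re w+\beta_2\Im w)+\beta_0,
$$
where
\begin{align*}
a&=12-\nu k^2+6k\epsilon\psi+D(1+9\psi^2),\\
\beta_1&=3\psi+\nu h-\eta(k^2-j+3h\psi)-4D\psi,\\
\beta_2&=1+\nu j-\eta(h+3j\psi-k^2\psi)-D(1-3\psi^2),\\
\beta_0&=6\mu-2k^2-\nu(h^2+j^2)+2k\epsilon(h-j\psi)+Dk^2(1+\psi^2).
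\end{align*}
We estimate the four coefficients in turn.

(i) \emph{$a\ge10$.} By \eqref{I1} and \eqref{I3},
$\eta\psi=2b(1-D)/K\ge r(1-D)/6$. So $6k\epsilon\psi\ge k^2r(1-D)$, and the
definition of $\nu$ gives
$$
a\ge12-k^2D(1+\psi^2)+D(1+9\psi^2)\ge12-2D\ge10 .
$$

(ii) \emph{$\beta_1^2\le\frac{27}{16}r^2$.} By \eqref{I3} and \eqref{I4},
$$
\beta_1=\tau+k\epsilon+\psi(j-3+4D)=\tfrac12r\theta(3+3D+j).
$$
Since $j\le3/2$, this gives
$$
0\le\beta_1\le\frac r4\cdot\frac{\theta(15-9\theta^2)}{1+\theta^2}.
$$
The last fraction has derivative $3(1-3\theta^2)(5+\theta^2)/(1+\theta^2)^2$. On
$[0,1/\sqrt3]$ it is therefore at most its final value, which is $3\sqrt3$.

(iii) \emph{$|\beta_2|\le r$.} By \eqref{I3}, \eqref{I4} and \eqref{eq-keps},
$$
\beta_2=\mu-(1-D)-\psi(k\epsilon+3D\psi)=\mu-(1-D)-\psi\theta(3+D)
=\mu-\tfrac32r(1-D).
$$
We have $\mu\ge Kb\theta^2/4\ge\frac9{16}r(1-D)$, so $\beta_2\ge-r$. For the upper
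bound, \eqref{I2} gives $\mu=Kr/4-2=3r-2-rD\mu/2$. Therefore
$$
2(\beta_2-r)+4=r+rD(3-\mu)\le\max\{r,\ r(4-\mu)\}.
$$
The right side is at most $4$, because $r\le8/3$ and
$r(4-\mu)\le r(6-\frac94r)\le4$.

(iv) \emph{$\beta_0\ge k^2(D+2\rho)+j/3$.} By \eqref{I4},
$$
\beta_0=6\mu-2k^2-h^2\rho-j(\mu+h\psi)+Dk^2(1+\psi^2).
$$
By \eqref{I2} and \eqref{eq-16j},
$$
6\mu-2k^2=j+\tfrac32K\rho,\qquad \mu+h\psi=\tfrac12K\rho+k^2-1,\qquad
h^2=\frac{K^2}{12}-\frac{4Kj}{3b}.
$$
Substituting these gives
$$
\beta_0=Dk^2(1+\psi^2)+\frac16Kk^2\rho+j\Bigl(2-k^2+\frac{4K\rho}{3b}\Bigr).
$$
Since $4K\rho/b\ge Kb\theta^2=K\rho-5+3k^2$, the last bracket is at least
$(1+K\rho)/3$. As $K/6=2-j/3$ and $K\ge k^2$, the estimate follows.

\medskip
By (ii) and (iii), $\beta_1^2+\beta_2^2\le2.7\,r^2$. Together with (i) and (iv), this
gives
$$
Q_1\ge\beta_0-\frac{k^2(\beta_1^2+\beta_2^2)}a
\ge\frac j3+k^2\bigl(D+2\rho-0.27\,r^2\bigr).
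$$
We claim that the bracket is at least $0.01$. For $1/5\le\rho\le5/3$, the concave
function $2\rho-0.27(1+\rho)^2$ exceeds $0.01$ at both endpoints, and $D\ge0$. For
$\rho\le1/5$ we have $r(1+9\rho)\le3.36$, so \eqref{B2} gives
$D\ge0.29(1-3\rho)^2$. The bracket is then at least
$$
0.02-0.28\rho+2.34\rho^2\ \ge\ 0.02-\frac{0.28^2}{9.36}\ >\ 0.01 .
$$
This proves the claim. Since $2j+k^2=3$, we conclude that
$$
Q_1\ge\frac j3+\frac{k^2}{100}\ge\frac3{100}>\frac1{40}.\eqno\qed
$$

\end{document}
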